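\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal{D}}

\title{Deterministic Incremental APSP with Stretch $\log^{2+o(1)} n$\\ and Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic distance oracle for undirected graphs with weights in $[1,W]$ under edge insertions. It has stretch $\log^2 n\cdot(\log\log n)^{O(1)}$, query time $O(\log\log n)$ and total update time $O(m\log\log\log n+n\log^6(nW))$. The previous oracle with polylogarithmic update time, due to Forster, Nazari and Probst Gutenberg, has the same query time, a slightly larger update time, and a stretch bound of about $\log^{68}n$.

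For polynomially bounded weights and every $k$, we also obtain stretch $O(k)$ deterministically with amortized update time $n^{1/k+o(1)}$. This matches the static trade-off of Thorup and Zwick up to a constant in the stretch and $n^{o(1)}$ in the time.
\end{abstract}

\section{Introduction}

An incremental distance oracle receives the edges of a weighted undirected graph one at a time and answers distance queries in between. It has \emph{stretch} $s$ if every answer lies between the distance and $s$ times the distance. Deterministic oracles remain correct when the next insertion depends on earlier answers. This matters when the oracle runs inside another algorithm, as in the greedy spanner constructions of \cite{ADFSW17,GKPZZ26}, where the stretch of the oracle also determines the quality of the output.

The natural benchmark is the static oracle of Thorup and Zwick \cite{TZ05}, derandomized in \cite{RTZ05}. On a graph with $n$ vertices and $m$ edges it achieves stretch $2k-1$ in time $\tilde O(kmn^{1/k})$. With polylogarithmic time per edge, this is stretch $O(\log n/\log\log n)$. Deterministic incremental oracles have been far from the benchmark at both ends of the trade-off.
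\begin{itemize}
\item Polylogarithmic stretch with polylogarithmic update time was achieved by Forster, Nazari and Probst Gutenberg \cite{FNP23}, in total time $O(m\log n\log\log n+n\log^6(nW)\log\log n)$ and with query time $O(\log\log n)$. Their analysis loses a factor $235885$ on each of about $\log_{6/5}\log n$ levels, which gives stretch about $\log^{68}n$. These constants were not optimized, but every constant lost per level enters the exponent.
\item With update time $n^{1/k}$, the stretch bounds of \cite{ADFSW17,CGHPS20,HLS24} are at least exponential in $k$.
\end{itemize}

\paragraph{Our Result.}
We bring the exponent of the stretch down to $2+o(1)$ while keeping the query time of \cite{FNP23} and reducing both terms of its update time.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected $n$-vertex graph that undergoes $m$ insertions of edges with real weights in $[1,W]$. A distance oracle for $G$ with stretch $\log^2n\cdot(\log\log n)^{O(1)}$ and worst-case query time $O(\log\log n)$ can be maintained deterministically in total time $O(m\log\log\log n+n\log^6(nW))$.
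\end{theorem}

With more time, the main component of this oracle gives stretch linear in $k$.

\begin{theorem}\label{thm:tradeoff}
Let $W=n^{O(1)}$. For every integer $k\ge1$, an oracle with stretch $O(k)$ and worst-case query time $O(\log\log n)$ can be maintained deterministically under $m$ insertions in total time $(m+n)\cdot n^{1/k}\cdot2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

Both update bounds are amortized, and the hidden constants are large. Theorem~\ref{thm:main} is still about a factor $\log n$ away from the static benchmark; Section~\ref{sec:overview} explains where this factor is lost. Apart from a static dictionary, the proofs use no external result.

\paragraph{Prior Work.}
For \emph{insertions only}, Alstrup et al.\ \cite{ADFSW17} handle distances up to $d$ deterministically in total time $O(m^{1+\eps}d)$, with stretch exponential in $1/\eps$. Chen et al.\ \cite{CGHPS20} obtain stretch $(2r-1)^t$ with worst-case update and query time $\tilde O(m^{1/(t+1)}n^{t/r})$. To our knowledge, the stretch of \cite{FNP23} has not been improved for polylogarithmic update time, even with randomization. For a single source, stretch $1+\eps$ is possible in almost-linear total time \cite{Liu25}.

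For \emph{deletions only}, stretch $O(k)$ with amortized update time $n^{1/k+o(1)}$ is known for randomized algorithms against an oblivious adversary \cite{Che18,LN22}. The deterministic oracles of \cite{Chu21,BGS21} have larger stretch and superpolylogarithmic update time.

Deterministic \emph{fully dynamic} oracles were given by Chuzhoy and Zhang \cite{CZ23} and by Haeupler, Long and Saranurak \cite{HLS24}. The latter has stretch $2^{\mathrm{poly}(1/\eps)}$ and worst-case update time $O(n^\eps)$. The oracles of \cite{KMP24,KMZ25} have stretch and update time $m^{o(1)}$.

\section{Overview}\label{sec:overview}

\paragraph{Review of the hierarchy of \cite{ASZ20,FNP23}.}
Following Andoni, Stein and Zhong \cite{ASZ20}, the oracle of \cite{FNP23} maintains graphs $H_1,H_2,\dots$ on fewer and fewer vertices. Every vertex has a \emph{pivot} in the next graph, and a query that cannot be answered locally is passed to the pivots. A level spends $\mathrm{poly}(b)$ time per vertex, shrinks the vertex set by a factor $b$, and loses a constant factor in the stretch. The time saved pays for a polynomially larger $b$ on the next level, so there are $\Theta(\log\log n)$ levels.

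We keep this outline but take much longer steps. With $\beta^{O(1)}$ time per vertex, one of our levels shrinks the vertex set by about $\beta^t$ and loses a factor $O(t^2)$. We can take $t$ proportional to $\log\beta/\log\log(nW)$, so $t$ roughly squares from level to level. There are $O(\log\log\log n)$ levels, and the product of their values of $t$ is about $\log n$. The idea of multiplying the exponent by $t$ in each round also appears in the parallel spanner algorithm of \cite{BDGMN21}.

\paragraph{Covers whose radius grows additively.}
The main tool is a sparse cover in the sense of \cite{AP90}: a family of clusters of radius $O(tr)$ such that every ball of radius $r$ lies in a cluster, except near a small set of \emph{terminals}. Statically, one can proceed as in \cite{TZ05,BS07,RTZ05}. Every vertex starts with its own label. In each round, labels are sent to distance $r$. Vertices that see few labels are covered, and the others take a new label from a small hitting set. Each round adds $O(r)$ to the radius.

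Under insertions the sets to be hit arrive online, and each new set can avoid all labels chosen so far. The usual remedy \cite{ADFSW17} is to choose disjoint balls instead, which multiplies the radius by a constant in each round.

\paragraph{Postponing the hitting set.}
Our main new idea is to wait. We give the subgraph induced by the neighborhood of the congested vertices to a fresh copy of the whole data structure, with half the capacity. When this copy is full, we compute \emph{one} static hitting set for all of its vertices and label them permanently. The remaining vertices fit into a second copy. This halving is reminiscent of the logarithmic method \cite{BS80}. Since the copies start from scratch, their radii do not add up, and a round costs only a polylogarithmic factor in time and in the number of labels.

\paragraph{Long distances.}
This cover is fast only when $r$ is a small integer. We reduce to that case by a hopset that is built scale by scale, as in \cite{Coh00,HKN18,LN22}. Its hubs are chosen by disjoint balls, as in \cite{ADFSW17}, and its analysis follows that of the Thorup--Zwick emulator \cite{TZ06}. We stop after $t$ ranks of hubs and make the remaining hubs terminals.

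\paragraph{Dense levels.}
A level has few vertices but may have $m$ edges, and the cover spends $\beta^{O(1)}$ time on each edge. We therefore use the cover as a filter for its own input, in the manner of the approximate greedy spanner \cite{ADDJS93,ADFSW17}. An edge inside a cluster is dropped, and an edge close to the terminals is passed to the next level once. Few edges remain. The projection of edges to pivots, the edges between successive pivots, and the segmentation of paths are taken from \cite{ASZ20,FNP23}.

The filter and the cover each lose a factor $O(t)$, which is why the exponent is $2$. The same quadratic loss occurs in Wulff-Nilsen's static oracle \cite{Wul12}, which has stretch $2k-1$ and preprocessing time $O(\sqrt k\,m+kn^{1+O(1/\sqrt k)})$.

\section{Preliminaries}

\paragraph{Basic Notation.}
Graphs are undirected and may have parallel edges. Self-loops are discarded. The \emph{size} of a graph is its number of vertices plus its number of edges. We write $d_H$ for distances in $H$, and $d_H(u,X)$ for the distance to a set, which is $\infty$ if $X$ is empty or unreachable. Let $B_H(u,r)=\{v:d_H(u,v)\le r\}$. Logarithms are to base $2$.

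An \emph{incremental} graph starts empty and receives vertices and edges. The work that follows one insertion is a \emph{stage}. Invariants are asserted at the end of each stage.

\paragraph{Weights and Model.}
We round all input weights up to powers of two, which costs a factor $2$ in the stretch. From now on $G$ is the rounded graph. Words have at least $\log(nW)$ bits, and arithmetic on weights, including computing $\lceil\log w\rceil$, takes constant time. We assume that $n$ exceeds a sufficiently large constant.

\paragraph{Dictionaries.}
A static dictionary on $q$ one-word keys with constant worst-case lookup time can be built deterministically in time $O(q\log q)$ \cite{HMP01}. By rebuilding, we maintain one under $q$ insertions in total time $O(q^2\log q)$.

\paragraph{Searches.}
We use the incremental version of the Even--Shiloach algorithm \cite{ES81}. Let $\Gamma$ be an incremental graph with non-negative integer lengths. A \emph{search of depth $r$} from a growing set of sources keeps a set of \emph{reached} vertices. Each has an estimate in $\{0,\dots,r\}$ and an \emph{origin}, which is a source whose distance is at most the estimate.

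A new source is offered the value $0$. A reached vertex offers its estimate plus the edge length along each new edge, and along all of its edges when its estimate changes. An offer of at most $r$ is accepted, together with the sender's origin, if the recipient is unreached or has a larger estimate. We may \emph{stop} a search, or \emph{bar} it from vertices that it has not reached.

\begin{fact}\label{fact:search}
Suppose that a search has not been stopped and has been barred only from vertices of $F$. Then the endpoint of every path of length $\ell\le r$ that starts at a source and avoids $F$ is reached, with estimate at most $\ell$. A search performs $O((r+1)(1+\deg v))$ operations for each reached vertex $v$.
\end{fact}

The first statement follows by induction along the path. The second holds because a vertex takes at most $r+1$ estimates. A vertex keeps the searches that have reached it in a balanced tree, so an operation takes time logarithmic in their number. If all lengths are multiples of some unit, the bound applies with $r$ measured in that unit.

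\section{Full Algorithm and Analysis}

Section~\ref{sec:sparsifier} defines our covers and turns a cover into one level of the hierarchy. Section~\ref{sec:cover} shows how to maintain covers. Section~\ref{sec:query} assembles the levels and gives the query algorithm.

In the first two subsections, the input graph has at most $N$ vertices and its weights are powers of two in $[1,\Lambda]$. We fix integers $I\ge\log(N\Lambda)$ and $L\ge I+1$, and call $0,1,\dots,I$ the \emph{scales}. Every finite distance in a subgraph of the input is at most $2^I$.

\subsection{A Distance-Preserving Vertex Sparsifier from a Cover}\label{sec:sparsifier}

\begin{definition}[Cover]\label{def:cover}
Let $\alpha\ge16$ be a power of two and let $\kappa\ge1$. An \emph{$(\alpha,\kappa)$-cover} of an incremental graph $S$ maintains the following explicitly.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c:pivot} There is a growing set $T$ of \emph{terminals}. Every vertex $v$ has a non-increasing value $\rho(v)\le16\,d_S(v,T)$ that is $0$, $\infty$, or one of $1,2,4,\dots,2^{I+4}$. If $\rho(v)$ is finite, $v$ has a \emph{pivot} $p(v)\in T$ with $d_S(v,p(v))\le\rho(v)$. The pivot changes only when $\rho(v)$ does.
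\item\label{c:radius} For every scale $i$ there is a growing family of growing vertex sets, called \emph{clusters}. Each has a fixed \emph{center} at distance at most $\alpha2^i$ from all of its members. Membership can be tested in constant time.
\item\label{c:home} If $\rho(v)>\alpha2^i$, then $v$ has a \emph{home} $A_i(v)$. This is a cluster of scale $i$ that contains $B_S(v,2^i)$.
\item\label{c:overlap} At each scale, a vertex joins at most $\kappa$ clusters and is assigned a home at most $\kappa$ times.
\end{enumerate}
\end{definition}

Property \ref{c:pivot} and the triangle inequality give, for all vertices $x$ and $y$,
\begin{equation}\label{eq:lip}
\rho(y)\le16\,d_S(y,T)\le16\bigl(\rho(x)+d_S(x,y)\bigr).
\end{equation}

\paragraph{The Sparsifier.}
Given an incremental graph $H$, we maintain a subgraph $S$ on the same vertices, a cover of $S$, and an incremental graph $H'$ with vertex set $T$. To \emph{project} an edge $xy$ of weight $w$ is to insert the edge $p(x)p(y)$ into $H'$, with weight $\rho(x)+w+\rho(y)$ rounded up to a power of two. Algorithm~\ref{alg:insert} handles a new edge of $H$.

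\begin{algorithm}[ht]
\DontPrintSemicolon
\eIf{$\rho(x)\le\alpha2^i$ and $\rho(y)\le\alpha2^i$}{
  \emph{forward} the edge: project it now, and never again\;
}{
  name the endpoints so that $\rho(x)>\alpha2^i$\;
  \leIf{$y\in A_i(x)$}{\emph{drop} the edge}{\emph{keep} it: insert it into $S$}
}
\caption{\textsc{Insert}$(xy)$, for an edge of weight $2^i$}\label{alg:insert}
\end{algorithm}

The graph $H'$ receives two more kinds of edges.
\begin{enumerate}
\item Let $X$ consist of the edges of $S$ and, for every cluster of scale $i$, an edge of weight $\alpha2^i$ from its center to each member. An edge of $X$ is projected as soon as $\rho$ is finite at both endpoints, and again whenever one of these two values changes.
\item When $\rho(v)$ drops from a finite value $\rho_{\rm old}$, we join the old and the new pivot of $v$ by a \emph{history edge} of weight $2\rho_{\rm old}$.
\end{enumerate}

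\begin{lemma}\label{lem:size}
Suppose that the cover can handle graphs of size $5NL\kappa$. Then $S$ never exceeds this size. The graph $H'$ has at most $|E(H)|+O(NL^2\kappa)$ edges, whose weights are powers of two in $[1,4\alpha2^I]$. Apart from maintaining the cover, the total time is $O(|E(H)|+NL^2\kappa)$.
\end{lemma}
\begin{proof}
Consider the stage in which an edge $xy$ of weight $2^i$ is kept. Before it, $y\notin A_i(x)$. After it, $y\in B_S(x,2^i)$. By \ref{c:home}, one of three events occurs in this stage: $\rho(x)$ falls to $\alpha2^i$ or below, $x$ is assigned a new home of scale $i$, or $y$ joins a cluster of scale $i$. By \ref{c:overlap} there are at most $NL(1+2\kappa)$ such events. Hence, while the capacity of the cover is respected, $S$ has size at most $4NL\kappa$, and the next insertion respects the capacity too.

It follows that $X$ has $O(NL\kappa)$ edges. Each value $\rho(v)$ changes $O(L)$ times, so there are $O(NL^2\kappa)$ projections of edges of $X$ and $O(NL)$ history edges. Algorithm~\ref{alg:insert} takes constant time and projects at most one edge. Finally, every weight is at most $2\cdot2^{I+4}+\alpha2^I\le3\alpha2^I$ before rounding.
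\end{proof}

The main result of this subsection is that $H'$ preserves distances up to a factor $O(\alpha^2)$ and an additive term for reaching the pivots.

\begin{theorem}\label{thm:sparsifier}
We have $d_{H'}\ge d_H$ on pairs of terminals. Moreover, let $u,v$ be vertices with $d=d_H(u,v)<\infty$. Then:
\begin{enumerate}[label=(\roman*)]
\item\label{s:one} $d_S(u,v)\le2\alpha d$ or $\rho(u)=O(\alpha d)$;
\item\label{s:two} if $\rho(u)$ is finite, then so is $\rho(v)$, and $\rho(u)+d_{H'}(p(u),p(v))+\rho(v)=O(\alpha^2d+\rho(u))$.
\end{enumerate}
\end{theorem}

We first deal with paths of $S$.

\begin{lemma}\label{lem:segment}
If $\ell=d_S(a,z)$ and $\rho(a)$ are finite, then $d_{H'}(p(a),p(z))=O(\alpha\ell+\rho(a))$.
\end{lemma}
\begin{proof}
By \eqref{eq:lip}, $\rho$ is finite on the component of $a$. An edge $xy$ of $X$ of weight $w$ satisfies $d_S(x,y)\le w$, so by \eqref{eq:lip} its current projection has weight $O(\rho(x)+w)$.

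We walk along a shortest path from $a$ to $z$ in $S$. Let $x\ne z$ be the current vertex. If $\rho(x)\le\alpha$, put $y=x$. Otherwise let $i$ be the largest scale with $\alpha2^i<\rho(x)$, and let $y$ be the last vertex of the path with $d_S(x,y)\le2^i$. Since $\rho(x)\le\alpha2^I$, we have $i<I$ and so $\rho(x)\le\alpha2^{i+1}$. Both $x$ and $y$ lie in $A_i(x)$. They are therefore joined through its center $c$ by two edges of $X$ of weight less than $\rho(x)$, and $\rho(c)=O(\rho(x))$ by \eqref{eq:lip}. In both cases,
\[
d_{H'}(p(x),p(y))=O(\rho(x)).
\]

If $y=z$, the walk ends, and this last step costs $O(\rho(a)+\ell)$ by \eqref{eq:lip}. Otherwise let $y'$ be the successor of $y$. Then $d_S(x,y')\ge\rho(x)/(2\alpha)$: in the first case because weights are at least $1$, and in the second because $d_S(x,y')>2^i$. By \eqref{eq:lip}, the projection of $yy'$ has weight $O(\rho(x)+d_S(x,y'))$. Thus $d_{H'}(p(x),p(y'))=O(\alpha\,d_S(x,y'))$, and we continue from $y'$. These steps cost $O(\alpha\ell)$ in total.
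\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsifier}]
By \ref{c:pivot}, \ref{c:radius} and $S\subseteq H$, every edge of $H'$ is at least as heavy as the distance in $H$ between its endpoints at the time of its insertion. Distances only decrease, so $d_{H'}\ge d_H$.

The endpoints of a dropped edge of weight $w$ share a cluster of scale $\log w$, so their distance in $S$ is at most $2\alpha w$. Fix a shortest path from $u$ to $v$ in $H$. If it has no forwarded edge, then $d_S(u,v)\le2\alpha d$, and \ref{s:two} follows from \eqref{eq:lip} and Lemma~\ref{lem:segment}.

Otherwise, remove the forwarded edges. The path splits into segments, some of which may be single vertices. The ends of a segment of length $\ell$ are at distance at most $2\alpha\ell$ in $S$. One of them is incident to a forwarded edge of the path, say of weight $w$, and so has $\rho\le\alpha w$. Applying \eqref{eq:lip} to the first and last segments gives $\rho(u),\rho(v)=O(\alpha d)$, which proves \ref{s:one}. By Lemma~\ref{lem:segment}, the pivots of the ends of a segment are at distance $O(\alpha^2\ell+\alpha w)$ in $H'$. Each forwarded edge is charged by at most two segments.

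It remains to cross a forwarded edge $xy$ of weight $w$. Its projection has weight $O(\alpha w)$ and joins the pivots that $x$ and $y$ had at that time. Since then, $\rho(x)\le\alpha w$ has at least halved at every change. So history edges of total weight at most $4\alpha w$ lead to the current pivot of $x$, and likewise for $y$. Summing over segments and forwarded edges gives $d_{H'}(p(u),p(v))=O(\alpha^2d)$.
\end{proof}

\subsection{Algorithms for Maintaining the Cover}\label{sec:cover}

The main result of this subsection is a cover with $\alpha=O(t)$ whose number of terminals decreases exponentially in $t$.

\begin{theorem}\label{thm:cover}
Let $S$ have size at most $\mu$. Let $t\ge3$ and $\beta\ge L^{3t}$ be integers, and assume that $L\ge2^{16}$ and $L\ge\log(\mu\beta^3)+4$. An $(O(t),\beta^2)$-cover of $S$ with at most $\mu\beta^{4-t}$ terminals can be maintained deterministically in total time $O(\mu\beta^6)$.
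\end{theorem}

We prove it first for short integer distances and then reduce all distances to short ones. At the end we give a simpler cover, which serves for the first levels of the hierarchy.

\paragraph{Covering Short Distances.}
The following lemma is the core of the paper.

\begin{lemma}\label{lem:short}
Let $b\ge2$ and $r,t\ge1$ be integers. Let $\Gamma$ be an incremental graph with non-negative integer lengths and $|V(\Gamma)|+2|E(\Gamma)|\le\nu$, where $\log\nu+2\le L$. In total time $O(\nu brL^{2t})$ one can deterministically maintain growing clusters with fixed centers, and give some vertices a permanent \emph{label} in $V(\Gamma)$, such that:
\begin{enumerate}[label=(\alph*)]
\item\label{a:home} every unlabeled vertex $u$ has a home cluster that contains $B_\Gamma(u,r)$;
\item\label{a:radius} a vertex is at distance at most $4tr$ from its label and from the center of each cluster containing it;
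\item\label{a:count} at most $2\nu(L^2/b)^t$ distinct labels are used;
\item\label{a:overlap} a vertex joins at most $2bL^t$ clusters and is assigned a home at most $2bL^t$ times.
\end{enumerate}
\end{lemma}

We first replace each vertex by a growing path of zero-length edges. The path has one main copy of the vertex and one further copy for each incident edge. This preserves distances and gives a graph with maximum degree $3$ and at most $\nu$ vertices. A vertex inherits the clusters, home and label of its main copy, and a copy used as a center or label stands for its original. So we may assume that $\Gamma$ has maximum degree $3$.

For $0\le j\le t$ and $0\le s<L$ we define a data structure $\D(j,s)$ for such graphs with at most $2^s$ vertices. The lemma is proved by $\D(t,\lceil\log\nu\rceil)$. The structure $\D(0,s)$ labels every vertex by itself and has no clusters. The structure $\D(j+1,s)$ consists of four parts, which are updated in this order.

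\begin{enumerate}
\item Run $\D(j,s)$ on $\Gamma$. Call its labels \emph{old}.
\item For every old label $c$, run a search of depth $r$ from the vertices with old label $c$. Its reached set is a cluster $A_c$ with center $c$. A vertex that lies in $b$ of these clusters is \emph{full}, and all other searches of this part are barred from it. Let $F$ be the set of full vertices.
\item Run a search of depth $2r$ from $F$, and let $U$ be its reached set. The first $2^{s-1}$ vertices to enter $U$ form $U_1$, and all later ones form $U_2$. Run one copy of $\D(j+1,s-1)$ on the induced subgraph $\Gamma[U_1]$ and another on $\Gamma[U_2]$.
\item When $|U_1|$ reaches $2^{s-1}$, do the following once. For $v\in U_1$, let $Y_v$ be the set of centers of the $b$ clusters $A_c$ that contain the origin of $v$ in part 3. Compute a set $Z$ that meets every $Y_v$, by repeatedly taking a label that meets the most remaining sets. Fix $z_v\in Z\cap Y_v$. From then on, run a search of depth $r$ from $U_1$, and offer the label $z_v$ to every vertex reached with origin $v$.
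\end{enumerate}
For $s=0$ no vertex can be full, and parts 3 and 4 are omitted. Note that $|U_2|\le2^{s-1}$, so both copies respect their capacity.

The clusters of $\D(j+1,s)$ are those of parts 1--3. A label that a vertex receives in one of the two copies is also offered to it, and a vertex keeps the first label it is offered. Old labels are not offered. The home of an unlabeled vertex $u$ is chosen as follows.
\begin{enumerate}[label=(H\arabic*)]
\item\label{h:one} If $u$ has no old label, it is the home of $u$ in $\D(j,s)$.
\item\label{h:two} If $u$ has old label $c$ and $d_\Gamma(u,F)>r$, it is $A_c$.
\item\label{h:three} Otherwise it is the home of $u$ in the copy that contains $u$.
\end{enumerate}
The search of part 3 tells us whether $d_\Gamma(u,F)>r$.

\begin{claim}\label{clm:correct}
The structure $\D(j,s)$ satisfies \ref{a:home}, and it satisfies \ref{a:radius} with the bound $4jr$.
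\end{claim}
\begin{proof}
We use induction on $j$, and for fixed $j$ on $s$. The case $j=0$ is clear. Consider $\D(j+1,s)$.

For \ref{a:home}, case \ref{h:one} holds by induction. In case \ref{h:two}, the ball $B_\Gamma(u,r)$ has no full vertex, so it lies in $A_c$ by Fact~\ref{fact:search}. In case \ref{h:three} we have $d_\Gamma(u,F)\le r$, so the ball lies in $U$. If part 4 has not started, then $U=U_1$. If it has started, then $d_\Gamma(u,U_1)>r$ because $u$ is unlabeled, so the ball lies in $U_2$. Either way, the ball lies in the graph of one copy. It contains the shortest paths from $u$ to its vertices, so it equals the ball of radius $r$ in that graph. As $u$ is unlabeled in the copy, its home there contains the ball.

For \ref{a:radius}, the members of $A_c$ are within $4jr+r$ of $c$. Hence $v\in U_1$ is within $4jr+3r$ of every label in $Y_v$, and a vertex labeled in part 4 is within $4jr+4r$ of its label. The remaining clusters and labels satisfy the bound by induction, since distances in a subgraph are at least those in $\Gamma$.
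\end{proof}

\begin{claim}\label{clm:count}
The structure $\D(j,s)$ uses at most $2^s(L^2/b)^j$ labels.
\end{claim}
\begin{proof}
Let $\lambda(j,s)$ be the largest possible number of labels. Then $\lambda(0,s)\le2^s$ and $\lambda(j+1,0)=0$. If part 4 is executed, the sets $Y_v$ are subsets of size $b$ of a universe of at most $\lambda=\lambda(j,s)$ labels, so $\lambda\ge b$. Each greedy step meets at least a $b/\lambda$ fraction of the remaining sets. After $q$ steps at most $2^{s-1}e^{-qb/\lambda}$ sets remain, so $|Z|\le(s-1)\lambda/b+1\le L\lambda/b$. Therefore
\[
\lambda(j+1,s)\le\frac Lb\,\lambda(j,s)+2\lambda(j+1,s-1).
\]
Unrolling in $s$ and using induction on $j$ gives $s<L$ terms, each at most $2^s(L/b)(L^2/b)^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
The two claims give \ref{a:home}--\ref{a:count}. For \ref{a:overlap}, let $\kappa(j,s)$ be the larger of the two quantities in the worst case for $\D(j,s)$. A vertex belongs to at most one of the two copies. It moves through the cases \ref{h:one}--\ref{h:three} only in increasing order. Hence
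\[
\kappa(j+1,s)\le\kappa(j,s)+b+\kappa(j+1,s-1),
\]
where the last term is absent for $s=0$. For $\kappa_j=\max_s\kappa(j,s)$ we get $\kappa_0=0$ and $\kappa_{j+1}\le L(\kappa_j+b)$, so $\kappa_t\le2bL^t$.

The searches of $\D(j+1,s)$ reach each vertex at most $b+2$ times, and take time $O(2^sbrL)$. The greedy hitting set takes time $O(2^sbL)$ with a priority queue. Passing on the changes reported by the three substructures takes time $O(2^sbL^t)$. So the total time $\tau$ satisfies
\[
\tau(j+1,s)\le\tau(j,s)+2\tau(j+1,s-1)+O(2^sbrL^t).
\]
For $\tau_j=\max_s\tau(j,s)/2^s$ we get $\tau_0=O(1)$ and $\tau_{j+1}\le L(\tau_j+O(brL^t))$. Thus $\tau_t=O(brL^{2t})$.
\end{proof}

\paragraph{Reducing to Short Distances.}
Assume the hypotheses of Theorem~\ref{thm:cover}. Let $\eps=2^{-g}$ be the power of two with $100L\le1/\eps<200L$, and put $h=\eps^{-(t+1)}$. Since $L\ge2^{16}$, we have $h\le L^{3(t+1)/2}\le\beta$.

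\begin{lemma}\label{lem:hop}
In total time $O(\mu\beta^6)$ one can deterministically maintain a growing set $T_0$ of at most $2L\mu\beta^{-t}$ vertices and, for every scale $i$, an incremental graph $\Gamma_i$ on $V(S)$, with the following properties. The graph $\Gamma_i$ has at most $\mu\beta^3$ edges, its lengths are multiples of $2^i/h$, and $d_{\Gamma_i}\ge d_S$. Whenever $d_S(u,v)\le2^i$,
\[
d_{\Gamma_i}(u,T_0\cup\{v\})\le3\cdot2^i.
\]
\end{lemma}

For $i<0$ let $\Gamma_i$ have no edges. The other graphs are updated in increasing order of $i$. Fix $i\ge0$. Every length inserted into $\Gamma_i$ is rounded up to a multiple of $2^i/h$, and every edge of $S$ of weight at most $2^i$ is inserted. For $0\le\ell\le t$ put
\[
i_\ell=i-g(t-\ell),\qquad r_\ell=2^{i_\ell}=\eps^{t-\ell}2^i.
\]
The unit of rounding is then $\eps r_0$.

We maintain \emph{hubs} of ranks $0,\dots,t$, separately for each $i$. Every vertex is a hub of rank $0$, and hubs of rank $t$ are added to $T_0$. A hub $a$ of rank $\ell<t$ runs a search of depth $3r_\ell$ from itself in $\Gamma_{i_\ell}$. Whenever the search gives an estimate to a vertex $y$, we insert an edge $ay$ of that length into $\Gamma_i$.

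We stop the search, and call the hub \emph{heavy}, as soon as its reached set has $\beta^{\ell+1}$ vertices or has total degree at least $2\beta^{\ell+4}$ in $\Gamma_{i_\ell}$. This is checked before the edges of a newly reached vertex are scanned. A heavy hub then gets a \emph{parent} of rank $\ell+1$.
\begin{itemize}
\item If its reached set contains a vertex marked by a hub $a'$ of rank $\ell+1$, then $a'$ is the parent, and we insert an edge $aa'$ of length $6r_\ell$ into $\Gamma_i$.
\item Otherwise $a$ also becomes a hub of rank $\ell+1$. It is its own parent, and it marks the reached set.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:hop}]
All statements are proved by induction on $i$. Every inserted edge is at least as long as the distance of its endpoints in $S$. For an edge to a parent this holds because two searches of depth $3r_\ell$ have met. So $d_{\Gamma_i}\ge d_S$.

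\emph{Size and time.} The sets marked by hubs of rank $\ell+1$ are disjoint, and $\Gamma_{i_\ell}$ has at most $\mu$ vertices and total degree at most $2\mu\beta^3$. So the number of these hubs is at most
\[
\frac{\mu}{\beta^{\ell+1}}+\frac{2\mu\beta^3}{2\beta^{\ell+4}}=\frac{2\mu}{\beta^{\ell+1}}.
\]
This gives the bound on $|T_0|$. A search has depth $3h$ in the unit of its graph. So a hub of rank $\ell$ inserts at most $(3h+1)\beta^{\ell+1}+1\le5\beta^{\ell+2}$ edges, and $\Gamma_i$ has at most $\mu+10t\mu\beta^2\le\mu\beta^3$ edges. The search of such a hub takes time $O(hL\beta^{\ell+4})$. Over all hubs, ranks and scales this is $O(\mu\beta^4hL^2t)=O(\mu\beta^6)$.

\emph{Distances.} Let $\gamma_i=1+100\eps(i+1)\le2$ for $i\ge0$, and let $\gamma_i=1$ for $i<0$. We prove that $d_S(u,v)\le2^i$ implies
\begin{equation}\label{eq:hop}
d_{\Gamma_i}(u,T_0\cup\{v\})\le\gamma_i\,d_S(u,v)+12\eps2^i,
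\end{equation}
which is at most $3\cdot2^i$. For $i<0$ we have $u=v$. Let $i\ge0$ and $\gamma=\gamma_i-100\eps$, so that $\gamma_{i_\ell}\le\gamma$ for all $\ell<t$.

We walk along a shortest path from $u$ to $v$ in $S$. From the current vertex $x\ne v$, viewed as a hub of rank $0$, follow parents to the first hub $a$ that is not heavy. Let $\ell$ be its rank. The edges followed have total length at most $6\sum_{\ell'<\ell}r_{\ell'}\le12\eps r_\ell$. If $\ell=t$, then $a\in T_0$, and the walk ends at an extra cost of at most $12\eps2^i$.

Otherwise let $y$ be the last vertex of the path with $d_S(x,y)\le r_\ell/2$. Then $d_S(a,y)\le d_S(x,y)+12\eps r_\ell\le r_\ell$. By \eqref{eq:hop} at scale $i_\ell$, some vertex of $T_0\cup\{y\}$ is at distance at most
\[
\gamma\bigl(d_S(x,y)+12\eps r_\ell\bigr)+12\eps r_\ell\le\gamma\,d_S(x,y)+36\eps r_\ell\le3r_\ell
\]
from $a$ in $\Gamma_{i_\ell}$. The search of $a$ has reached this vertex, so $\Gamma_i$ has an edge to it, with rounding error at most $\eps r_\ell$. We thus get from $x$ to this vertex at cost at most $\gamma\,d_S(x,y)+49\eps r_\ell$.

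If the vertex lies in $T_0\cup\{v\}$, the walk ends, and $49\eps r_\ell\le49\eps^22^i\le12\eps2^i$. If not, it is $y$, and we take the next edge $yy'$ of the path. Since $d_S(x,y')>r_\ell/2$, the whole step costs at most
\[
\gamma\,d_S(x,y')+50\eps r_\ell\le\gamma_i\,d_S(x,y').
\]
We continue from $y'$. Summing over the steps proves \eqref{eq:hop}.
\end{proof}

\paragraph{Combining the Two Lemmas.}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Run Lemma~\ref{lem:hop}. For every scale $i$, run Lemma~\ref{lem:short} on $\Gamma_i$, with lengths measured in units of $2^i/h$ and with
\[
r=3h,\qquad b=\beta L^2,\qquad\nu=3\mu\beta^3.
\]
This provides the clusters and homes of scale $i$. Let $T$ consist of $T_0$ and all labels at all scales. Then
\[
|T|\le2L\mu\beta^{-t}+6L\mu\beta^{3-t}\le\mu\beta^{4-t}.
\]
At scale $i$, labels and centers are at distance at most $12t2^i$ in $S$. Let $\alpha$ be the least power of two that is at least $96t$. Every vertex stores its clusters of each scale in a dictionary, so \ref{c:radius} holds. Property \ref{c:overlap} holds because $2\beta L^{t+2}\le\beta^2$.

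For the pivots, run a search of depth $3\cdot2^i$ from $T$ in every $\Gamma_i$. A terminal has $\rho=0$ and is its own pivot. For any other vertex $v$, let $\rho(v)=4\cdot2^i$ for the least scale $i$ at which $v$ has been reached, or $\infty$ if there is none. Its pivot is its origin in that search at the time when $\rho(v)$ was set. If $d_S(v,T)\le2^i$, then Lemma~\ref{lem:hop}, applied to $v$ and a nearest terminal, shows that $v$ is reached at scale $i$. Hence $\rho(v)\le8\,d_S(v,T)$, and \ref{c:pivot} holds.

For \ref{c:home}, suppose that $\rho(v)>\alpha2^i$. Then $d_S(v,T)>12t2^i$. So $v$ is unlabeled at scale $i$, and $d_{\Gamma_i}(v,T_0)>3\cdot2^i$. Lemma~\ref{lem:hop} now gives $B_S(v,2^i)\subseteq B_{\Gamma_i}(v,3\cdot2^i)$, and the latter ball lies in the home of $v$.

Over all scales, Lemma~\ref{lem:short} takes time $O(\mu\beta^4hL^{2t+3})$. This is $O(\mu\beta^6)$, as $t\ge3$. The dictionaries take time $O(\mu L\beta^4\log\beta)$, and the searches from $T$ take time $O(\mu\beta^3hL)$.
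\end{proof}

\paragraph{A Cover with Small Overhead.}
Applying Theorem~\ref{thm:cover} directly to $G$ would cost a large power of $\log(nW)$ per vertex. We avoid this by first removing most vertices with the following cover, which is in the spirit of one level of \cite{FNP23}.

\begin{lemma}\label{lem:small}
Let $S$ have size at most $\mu$, and let $b\ge2$ be an integer. A $(16,b)$-cover of $S$ with at most $NL/b$ terminals can be maintained deterministically in total time $O(\mu Lb^2\log b)$.
\end{lemma}
\begin{proof}
For each scale $i$, take the edges of weight at most $2^i$ and round their weights up to multiples of $2^i/b$. In this graph, every vertex $u$ runs a search of depth $2\cdot2^i$ from itself. The reached set is a cluster $A_u$ with center $u$. We stop the search, and call $u$ \emph{heavy} at scale $i$, when $|A_u|=b$ or when the search is about to enter a vertex that already lies in $b$ clusters of this scale. Let $Y$ be $A_u$ in the first case, and the set of centers of those $b$ clusters in the second. Then $|Y|=b$ and $Y\subseteq B_S(u,4\cdot2^i)$.

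If $Y$ contains a vertex marked at scale $i$ by a terminal, we \emph{offer} that terminal to $u$. Otherwise $u$ becomes a terminal and marks $Y$. The marked sets are disjoint, so each scale creates at most $N/b$ terminals. In addition, any terminal in $A_u$ is offered to $u$. A terminal offered at scale $i$ is within $8\cdot2^i$ of $u$. Terminals have $\rho=0$ and are their own pivots. For any other vertex $u$, let $\rho(u)=8\cdot2^i$ for the least scale $i$ with an offer, or $\infty$ if there is none, and let $p(u)$ be the first terminal offered at that scale.

Suppose that $u$ is not heavy at scale $i$. Consider a shortest path from $u$ of weight at most $2^i$. Every prefix with at most $b$ edges has rounded length at most $2\cdot2^i$, and so lies in $A_u$. As $|A_u|<b$, the whole path lies in $A_u$. Thus $B_S(u,2^i)\subseteq A_u$.

Consequently, if $d_S(u,T)\le2^i$, then $u$ is a terminal or has an offer at scale $i$, whether or not it is heavy. This gives $\rho(u)\le16\,d_S(u,T)$. If $\rho(u)>16\cdot2^i$, then $u$ is not heavy at scale $i$, and $A_u$ serves as its home.

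At each scale a vertex is reached by at most $b$ searches, each of depth $2b$ units. This gives \ref{c:overlap}. It also bounds the time for the searches and the dictionaries by $O(\mu b^2\log b)$ per scale.
\end{proof}

\subsection{The Hierarchy and the Query Algorithm}\label{sec:query}

The first graph of the hierarchy is $G$. Each further graph is the sparsifier $H'$ of the previous graph $H$. After a level finishes a stage, its new terminals and edges are passed to the next level one at a time.

\paragraph{Parameters.}
Let $L=\lceil\log^{1.01}(nW)\rceil$. There will be $O(\log\log\log n)$ levels, each with $\alpha=O(\sqrt{\log n})$. By Lemma~\ref{lem:size}, it suffices to increase $I$ by $O(\log n)$ from one level to the next. So $I=O(\log(nW)\log\log\log n)$, and $L\ge I+1$ holds on every level. A level whose vertex bound is below $1$ is empty, and the hierarchy ends there.

The hierarchy starts with \emph{small levels}, which use Lemma~\ref{lem:small}. For the $j$-th of them put
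\[
\delta_j=\tfrac14\left(\tfrac43\right)^{j-1},\qquad b_j=\lceil L^{1+\delta_j}\rceil.
\]
Its number of vertices is at most $N_j$, where $N_1=n$ and $N_{j+1}=N_jL^{-\delta_j}$. Note that $N_jL^{3\delta_j}=nL^{3/4}$ for all $j$. We use the capacity $\mu=5N_jLb_j$ required by Lemma~\ref{lem:size}. The cover then takes time
\[
O(N_jL^2b_j^3\log b_j)=O(nL^{5.75}\log L).
\]
After an absolute constant number of small levels, at most $M_1=n/L^{1000}$ vertices remain.

They are followed by $J=\lceil\log\log\log n\rceil$ \emph{large levels}, which use Theorem~\ref{thm:cover}. For $1\le j\le J$ put
\[
x_j=(\log n)^{2^{j-J-1}},\qquad t_j=\lceil18x_j\rceil,\qquad\beta_j=L^{3t_j},\qquad M_{j+1}=M_j\beta_j^{7-t_j}.
\]
The $j$-th large level uses the capacity $\mu=M_j\beta_j^3\ge5M_jL\beta_j^2$. If it has at most $M_j$ vertices, then it has at most $M_{j+1}$ terminals, and its cover takes time $O(M_j\beta_j^9)$.

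\begin{claim}\label{clm:param}
We have $M_j\beta_j^9\le n$ for all $j\le J$. Also $M_{J+1}<1$ and $\prod_jx_j\le\log n$.
\end{claim}
\begin{proof}
We have $1<x_1\le2$, $x_{j+1}=x_j^2$ and $x_J=\sqrt{\log n}$. Thus $t_1\le36$ and $\beta_1^9\le L^{972}$, which proves the first statement for $j=1$. Further, $9t_{j+1}\le171x_j^2\le t_j^2$. Hence
\[
M_{j+1}\beta_{j+1}^9=M_jL^{3(7t_j-t_j^2+9t_{j+1})}\le M_j\beta_j^7\le n.
\]
Next, $t_J(t_J-7)>\log n$ gives $M_{J+1}\le n2^{-t_J(t_J-7)}<1$. Finally, $\prod_jx_j\le(\log n)^{1/2+1/4+\cdots}=\log n$.
\end{proof}

The first statement also verifies the hypothesis $L\ge\log(\mu\beta^3)+4$ of Theorem~\ref{thm:cover}. The second shows that the last level has no terminals.

\paragraph{Update Time.}
By Lemma~\ref{lem:size}, a small level adds $O(nL^{5.75})$ edges and a large level adds $O(n)$. So every graph of the hierarchy has at most $m+O(nL^{5.75})$ edges. Each edge costs constant time outside the cover. The total update time is therefore
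\[
O\bigl(J\,(m+nL^{5.75}\log L)\bigr)=O\bigl(m\log\log\log n+n\log^6(nW)\bigr).
\]

\paragraph{Queries.}
A query calls Algorithm~\ref{alg:query} with $H=G$. The symbols $\alpha$, $\rho$, $p$ and $A_i$ refer to the cover on the level of $H$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\lIf{$u=v$}{\Return $0$}
let $i^*$ be the largest scale with $\alpha2^{i^*}<\rho(u)$, if there is one\;
\If{$i^*$ exists and $v\in A_{i^*}(u)$\label{ln:test}}{
  by binary search, find $i\le i^*$ with $v\in A_i(u)$ such that $i=0$ or $v\notin A_{i-1}(u)$\;
  \Return $2\alpha2^i$\label{ln:local}\;
}
\lIf{$\rho(u)=\infty$ or $\rho(v)=\infty$}{\Return $\infty$}
\Return $\rho(u)+\textsc{Query}(H',p(u),p(v))+\rho(v)$\label{ln:rec}\;
\caption{\textsc{Query}$(H,u,v)$}\label{alg:query}
\end{algorithm}

\begin{lemma}\label{lem:query}
Algorithm~\ref{alg:query} has stretch $\log^2n\cdot(\log\log n)^{O(1)}$ and takes time $O(\log\log(nW))$.
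\end{lemma}

\paragraph{Runtime Analysis.}
The binary search keeps an upper scale at which the membership test succeeds, and a lower scale that is $-1$ or at which the test fails. It needs no monotonicity, and the homes it uses exist by \ref{c:home}. It takes time $O(\log L)$ and is run on at most one level. Every other step takes constant time per level.

\paragraph{Lower Bounding the Estimate.}
In line~\ref{ln:local}, $u$ and $v$ share a cluster of scale $i$, so $d_H(u,v)\le2\alpha2^i$. For line~\ref{ln:rec} we use induction from the last level backwards, together with \ref{c:pivot}, the inequality $d_{H'}\ge d_H$, and the triangle inequality.

\paragraph{Upper Bounding the Estimate.}
Let $u\ne v$ and $d=d_H(u,v)<\infty$. Suppose first that the test in line~\ref{ln:test} succeeds. Then $2^i\le2\,d_S(u,v)$: for $i=0$ because weights are at least $1$, and otherwise by \ref{c:home} at scale $i-1$. So the answer is at most
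\begin{equation}\label{eq:local}
\min\{4\alpha\,d_S(u,v),\,2\rho(u)\},
\end{equation}
which is $O(\alpha^2d)$ by Theorem~\ref{thm:sparsifier}\ref{s:one}.

Now suppose that the test fails. We claim that $\rho(u)\le2\alpha\,d_S(u,v)$ whenever $d_S(u,v)$ is finite. If $i^*$ does not exist, then $\rho(u)\le\alpha$. If it exists, then $2^{i^*}<d_S(u,v)\le2^I$ by \ref{c:home}. So $i^*<I$, and $\rho(u)\le\alpha2^{i^*+1}$. This proves the claim. Theorem~\ref{thm:sparsifier}\ref{s:one} now gives $\rho(u)=O(\alpha^2d)$. By part \ref{s:two}, the algorithm reaches line~\ref{ln:rec}, and
\begin{equation}\label{eq:rec}
\rho(u)+d_{H'}(p(u),p(v))+\rho(v)=O(\alpha^2d).
\end{equation}

Hence each level multiplies the stretch by $O(\alpha^2)$. The small levels together contribute a constant. By Claim~\ref{clm:param}, the large levels contribute
\[
\prod_{j\le J}O(x_j^2)\le2^{O(J)}\log^2n=\log^2n\cdot(\log\log n)^{O(1)}.
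\]
This proves Lemma~\ref{lem:query}. Appendix~\ref{app:query} reduces the query time from $O(\log\log(nW))$ to $O(\log\log n)$, which completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
We ignore an edge if an earlier edge has the same endpoints and the same rounded weight. This takes time $O(\log n)$ per edge and leaves a graph $S$ of size at most $n^3$. We apply Theorem~\ref{thm:cover} to $S$, doubling $\mu\le2n^3$ and starting again whenever the capacity is exceeded. Let $L$ be a sufficiently large multiple of $\lceil\log n\rceil$, and put
\[
\beta=\Bigl\lceil\max\bigl\{n^{1/(6k)},\,2^{5\sqrt{\log n\log\log n}}\bigr\}\Bigr\rceil,\qquad t=5+\lceil\log_\beta(2n^3)\rceil.
\]
Then $t\le6+4\log n/\log\beta$, so $t=O(k)$. For large $n$ we have $\log L\le2\log\log n$, and so
\[
3t\log L\le36\log\log n+\tfrac{24}5\sqrt{\log n\log\log n}\le\log\beta.
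\]
Thus the theorem applies, and the total time for the covers is $O((m+n)\beta^6)$, as claimed. Since $\mu\beta^{4-t}<1$, there are no terminals, and every vertex has a home at every scale. For connected $u\ne v$, Algorithm~\ref{alg:query} therefore returns in line~\ref{ln:local}. By \eqref{eq:local}, its stretch is at most $4\alpha=O(k)$. It takes time $O(\log L)=O(\log\log n)$.
\end{proof}

{\small
\begin{thebibliography}{BDGMN21}
\bibitem[ADDJS93]{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 1993.
\bibitem[ADFSW17]{ADFSW17} S.~Alstrup, S.~Dahlgaard, A.~Filtser, M.~St\"ockel, C.~Wulff-Nilsen. Constructing light spanners deterministically in near-linear time. arXiv:1709.01960.
\bibitem[AP90]{AP90} B.~Awerbuch, D.~Peleg. Sparse partitions. FOCS 1990.
\bibitem[ASZ20]{ASZ20} A.~Andoni, C.~Stein, P.~Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC 2020.
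\bibitem[BDGMN21]{BDGMN21} A.~S.~Biswas, M.~Dory, M.~Ghaffari, S.~Mitrovi\'c, Y.~Nazari. Massively parallel algorithms for distance approximation and spanners. SPAA 2021.
\bibitem[BGS21]{BGS21} A.~Bernstein, M.~Probst Gutenberg, T.~Saranurak. Deterministic decremental SSSP and approximate min-cost flow in almost-linear time. FOCS 2021.
\bibitem[BS80]{BS80} J.~L.~Bentley, J.~B.~Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J. Algorithms}, 1980.
\bibitem[BS07]{BS07} S.~Baswana, S.~Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. \emph{Random Struct. Algorithms}, 2007.
\bibitem[CGHPS20]{CGHPS20} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, T.~Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
\bibitem[Che18]{Che18} S.~Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.
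\bibitem[Chu21]{Chu21} J.~Chuzhoy. Decremental all-pairs shortest paths in deterministic near-linear time. STOC 2021.
\bibitem[Coh00]{Coh00} E.~Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. \emph{J. ACM}, 2000.
\bibitem[CZ23]{CZ23} J.~Chuzhoy, R.~Zhang. A new deterministic algorithm for fully dynamic all-pairs shortest paths. STOC 2023.
\bibitem[ES81]{ES81} S.~Even, Y.~Shiloach. An on-line edge-deletion problem. \emph{J. ACM}, 1981.
\bibitem[FNP23]{FNP23} S.~Forster, Y.~Nazari, M.~Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. STOC 2023. arXiv:2211.04217.
\bibitem[GKPZZ26]{GKPZZ26} G.~Goranci, R.~Kyng, M.~Probst Gutenberg, Y.~Zhao, G.~Z\"ocklein. An online sparsification algorithm from the book. arXiv:2607.23098.
\bibitem[HKN18]{HKN18} M.~Henzinger, S.~Krinninger, D.~Nanongkai. Decremental single-source shortest paths on undirected graphs in near-linear total update time. \emph{J. ACM}, 2018.
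\bibitem[HLS24]{HLS24} B.~Haeupler, Y.~Long, T.~Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024.
\bibitem[HMP01]{HMP01} T.~Hagerup, P.~B.~Miltersen, R.~Pagh. Deterministic dictionaries. \emph{J. Algorithms}, 2001.
\bibitem[KMP24]{KMP24} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.
\bibitem[KMZ25]{KMZ25} R.~Kyng, S.~Meierhans, G.~Z\"ocklein. Bootstrapping dynamic APSP via sparsification. ESA 2025.
\bibitem[Liu25]{Liu25} Y.~P.~Liu. Incremental shortest paths in almost linear time via a modified interior point method. arXiv:2506.19207.
\bibitem[{\L}N22]{LN22} J.~{\L}\k{a}cki, Y.~Nazari. Near-optimal decremental hopsets with applications. ICALP 2022.
\bibitem[RTZ05]{RTZ05} L.~Roditty, M.~Thorup, U.~Zwick. Deterministic constructions of approximate distance oracles and spanners. ICALP 2005.
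\bibitem[TZ05]{TZ05} M.~Thorup, U.~Zwick. Approximate distance oracles. \emph{J. ACM}, 2005.
\bibitem[TZ06]{TZ06} M.~Thorup, U.~Zwick. Spanners and emulators with sublinear distance errors. SODA 2006.
\bibitem[Wul12]{Wul12} C.~Wulff-Nilsen. Approximate distance oracles with improved preprocessing time. SODA 2012.
\end{thebibliography}
}

\appendix
\section{Making the Query Time Independent of $W$}\label{app:query}

We use the standard bottleneck estimate to confine the binary search to $O(\log n)$ scales. For $0\le i\le\lceil\log W\rceil$, let $G_i$ be the subgraph of $G$ formed by the edges of weight at most $2^i$. Let $G_{-1}$ have no edges. For connected vertices $u\ne v$, let $i_0$ be the least $i$ such that they are connected in $G_i$. Since weights are powers of two,
\[
2^{i_0}\le d_G(u,v)\le n2^{i_0}.
\]

\begin{lemma}
With additional total update time $O(m+n\log n\log(2W))$, we can find $i_0$, or detect that $u$ and $v$ are disconnected, in time $O(\log\log n)$.
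\end{lemma}
\begin{proof}
Every vertex stores the name of its component in each $G_i$, and a merge renames the smaller side. A new edge of weight $2^i$ is tried in $G_i,G_{i+1},\dots$ until its endpoints already have the same name. For each $q\le\log n$, a vertex $x$ also stores the least $i$ such that its component in $G_i$ has at least $2^q$ vertices. Call this value $s_q(x)$, and let it be $\infty$ if there is no such $i$. We update these values by scanning a component whenever its size reaches a new power of two. Each vertex is renamed or scanned $O(\log n)$ times in each $G_i$, which gives the time bound.

Let $x\in\{u,v\}$ have the smaller component in $G_{i_0-1}$. Its component in $G_{i_0}$ is at least twice as large, so $i_0=s_q(x)$ for some $q$. The values $s_q(x)$ are non-decreasing in $q$, and connectivity in $G_i$ is monotone in $i$. So a binary search over $q$ finds the least value $s_q(x)$ at which $u$ and $v$ are connected. We do this for both choices of $x$ and take the minimum.
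\end{proof}

Now suppose that a query for a connected pair $u,v$ passes the test in line~\ref{ln:test} on the level of $H$, with the current pair $u',v'$. Let $d'=d_H(u',v')$. By \eqref{eq:rec}, $d'\le\log^{O(1)}n\cdot d_G(u,v)$. Put
\[
i^+=\min\{i^*,\,i_0+\lceil2\log n\rceil\}.
\]
We claim that $v'\in A_{i^+}(u')$. This is clear if $i^+=i^*$. Otherwise $\rho(u')>2^{i^+}\ge n^22^{i_0}\ge n\,d_G(u,v)$. For large $n$, this excludes the second alternative of Theorem~\ref{thm:sparsifier}\ref{s:one}. Hence $d_S(u',v')\le2\alpha d'\le2^{i^+}$, and the claim follows from \ref{c:home}.

If $i^+\le i_0$, we take $i=i^+$. Otherwise we run the binary search between $i_0$ and $i^+$. It finds a scale $i$ with $v'\in A_i(u')$ such that $i=i_0$ or $v'\notin A_{i-1}(u')$. We return $2\alpha2^i$ as before, and the lower bound on the estimate is unchanged. If $i>i_0$, then \eqref{eq:local} still holds. If $i\le i_0$, the returned value is at most $2\alpha\,d_G(u,v)$. This value is added to the final answer once, so the stretch grows by at most an additive $2\alpha=O(\sqrt{\log n})$. The search now takes time $O(\log\log n)$.

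\end{document}
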